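# Contact width and homologically essential knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Thurston–Bennequin inequality bounds the contact framing of a rationally null-homologous Legendrian knot in a tight contact 3-manifold. We show that a bound exists without any homological hypothesis. For every knot in a closed 3-manifold, the contact framings of its Legendrian representatives in all tight contact structures have a common upper bound, unless the knot meets a sphere exactly once. The bound follows from a thickening theorem for solid tori. That theorem also shows that the unknot is the only knot in $S^3$ whose contact width exceeds its maximal Thurston–Bennequin invariant by one. Finally, we show that rotation numbers of essential knots can be unbounded at a fixed framing.

## 1. Introduction

This paper concerns the largest contact framing that a knot can have in a tight contact 3-manifold. For a Legendrian knot $L$ with Seifert surface $\Sigma$, it is controlled by the inequality
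$$tb(L)+|r(L)|\le -\chi(\Sigma),$$
proved by Bennequin [Be] for the standard $S^3$ and by Eliashberg [El] for all tight contact structures. Baker and Etnyre [BE] extended it to knots of finite order in homology. Classifications of Legendrian knots begin with this inequality, since it guarantees that destabilization terminates.

A knot of infinite order in homology has no Seifert surface, even rationally. Its contact framing can still be compared with a reference framing (see [Ch] for related invariants), and one can ask whether it is bounded above. Bounds are known in special situations. For linear curves in $T^3$ and fibers of circle bundles, they come from lifting to a tight cover [K], [Gi2]. For knots that become null-homologous in a symplectic filling, they come from gauge theory [LM], [MR]. A tight contact structure need not be fillable or stay tight in covers, and to our knowledge the general question has remained open. Our goal is to answer it.

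Manifolds are connected and oriented, and contact structures are positive and cooriented. Let $K$ be a framed knot in a closed 3-manifold $M$, with meridian $\mu$ and longitude $\lambda$. On the boundary of a tubular neighborhood, the curve $p\mu+q\lambda$ has *slope* $p/q$. The slope of a convex torus is that of its dividing curves. For a contact structure $\xi$ on $M$, we consider two invariants:

- The *maximal twisting* $\overline t(K,\xi)$ is the supremum of the contact framings, measured against $\lambda$, of Legendrian knots isotopic to $K$.
- The *contact width* $w(K,\xi)$, introduced by Etnyre and Honda [EH], is the supremum of the finite slopes of convex tori bounding solid tori that represent $K$.

In both definitions $\lambda$ is carried along by the isotopy, and the supremum runs over all isotopies. If $\xi$ is tight, then $\overline t\le w\le\overline t+1$.

### 1.1. Bounded twisting and one-sided thickness

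There is one topological obstruction to a bound. Call $K$ a *light bulb knot* if some embedded sphere meets it transversely in exactly one point. Equivalently, $\mu$ bounds a disk in the exterior of $K$. Twisting twice along the sphere is isotopic to the identity and changes the framing of $K$ by two. Hence a light bulb knot has $\overline t=\infty$ in every contact structure. We prove that there is no other obstruction.

**Theorem 1.1.** *Let $K$ be a framed knot in a closed 3-manifold $M$, and suppose that $K$ is not a light bulb knot. There is a constant $C=C(M,K)$ such that*
$$\overline t(K,\xi)\le w(K,\xi)\le C$$
*for every tight contact structure $\xi$ on $M$.*

In an overtwisted manifold, connected sums with boundaries of overtwisted disks make $\overline t$ infinite. So tightness can be tested on any one knot that is not a light bulb knot.

Theorem 1.1 follows from a statement about thickening. The uniform thickness property of [EH] asks that every solid torus in a knot type thicken to a standard neighborhood of a Legendrian knot of maximal twisting. It fails for many knots [EH], [ELT], [Mc]. The following one-sided version holds for all knots except light bulb knots.

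**Theorem 1.2.** *Let $Z$ be the exterior of a framed knot whose meridian does not bound a disk in $Z$. There is an integer $C$ with the following property. Suppose that $\xi$ is a tight contact structure on $Z$ and that $\partial Z$ is convex, with two dividing curves of integer slope $n\ge C$. Then $(Z,\xi)$ contains a boundary-parallel convex torus of slope $\infty$.*

The constant can be computed from a Heegaard diagram of $Z$, though we make no attempt to optimize it.

The proof grows out of the analysis of the right-handed trefoil in [EH, §5]. Given a solid torus that cannot be thickened, Etnyre and Honda maximize the twisting of two auxiliary Legendrian curves in its complement. An annulus joining these curves then has no boundary-parallel dividing arcs, and edge-rounding determines the slope of the solid torus. The slopes that occur are $1,\frac12,\frac13,\dots$, which approach $0$ *from above only*. We replace the auxiliary curves by a system of tunnels and the annulus by the disks of a Heegaard diagram. The edge-rounding computation becomes a formula for the Euler characteristic of a surface, and its sign explains the one-sidedness.

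The other source of the proof is the work of Colin, Giroux and Honda [CGH]. They maximize twisting along the edges of a triangulation, arrange the dividing curves into stacks with fixed holonomy, and obtain branched surfaces that carry only surfaces of Euler characteristic zero. We follow that scheme, but do not use their results. Their finiteness theorems fix the dividing set on the boundary, whereas ours must vary. The new point is that a tube with large *positive* twisting enters the Euler characteristic with the opposite sign, and this forces a disk.

### 1.2. Widths in the 3-sphere and rotation numbers

Theorem 1.2 concerns only the exterior of the knot, so it can be applied at any rational slope. In the standard $S^3$ the unknot has $\overline{tb}=-1$ and $w=0$. McCullough [Mc] found nontrivial knots with $w>\overline{tb}$, but the extreme case turns out to characterize the unknot.

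**Theorem 1.3.** *Let $K$ be a nontrivial knot in $(S^3,\xi_{std})$. If $w(K)$ is rational, then it is the slope of a solid torus representing $K$. In particular, $w(K)<\overline{tb}(K)+1$.*

One might hope to strengthen Theorem 1.1 to a bound on twisting plus rotation number, as in the classical inequality. When $\xi$ is a trivial bundle, rotation numbers are defined for all knots by choosing a trivialization. Even then no such bound exists.

**Theorem 1.4.** *There is a Stein fillable contact structure, trivial as a plane bundle, on a closed hyperbolic 3-manifold $Y$ with $b_1(Y)=1$, with the following property. Every knot type of infinite order in $H_1(Y)$ contains Legendrian knots that are isotopic as contact-framed knots and whose rotation numbers are unbounded above and below.*

Section 2 collects what we need about convex surfaces. In Section 3 we deduce Theorems 1.1 and 1.3 from Theorem 1.2, which is proved in Section 4. Section 5 contains the proof of Theorem 1.4.

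## 2. Preliminaries

We use convex surface theory as developed in [Gi1] and [H1]. The dividing set of a convex surface $\Sigma$ is $\Gamma_\Sigma$. As usual, a bypass along an arc means a bypass along a Legendrian realization of that arc.

### 2.1. Solid tori, disks and balls

We recall three facts. The first two are in [H1]. The third combines Giroux's criterion with the Right-to-Life principle of [H2].

**(A)** A tight solid torus with convex boundary has finite slope $s$. For each rational $s'\le s$, it contains a concentric solid torus with two dividing curves of slope $s'$. If $s'$ is an integer, this is a standard neighborhood of a Legendrian knot with twisting $s'$.

**(B)** Let $D$ be a convex disk in a tight manifold, with Legendrian boundary on a convex surface $H$. Then $\Gamma_D$ consists of arcs, whose endpoints alternate along $\partial D$ with the points of $\Gamma_H$. Suppose there are at least two arcs, and one of them has adjacent endpoints, on either side of $p\in\Gamma_H$. Then $H$ has a bypass along the subarc of $\partial D$ joining the two neighbors of $p$ in $\Gamma_H\cap\partial D$.

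**(C)** The convex boundary of a tight ball has a connected dividing set. If a bypass move from the inside along some arc would leave the dividing set connected, then that bypass exists.

### 2.2. Left and right

Signs matter in what follows, so we fix them with a model. For the contact form $\sin z\,dx+\cos z\,dy$, the $z$-axis is Legendrian with negative twisting. On a cylinder about this axis, with angular coordinate $\psi$, the dividing set is $\{z+\psi\in\pi\mathbb Z\}$. Call the distance between adjacent dividing curves a *step*. The model and its mirror image give the first two rules below, and the third is the bypass attachment lemma of [H1].

**(D)** Follow a dividing curve once around a tube about a Legendrian arc, looking from outside the tube. It moves two steps to the right if the twisting is negative, and two steps to the left if the twisting is positive.

**(E)** Follow a dividing curve across a rounded convex edge of a 3-manifold, looking from outside. It moves half a step to the right.

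**(F)** Draw the attaching arc of a bypass horizontally. It crosses three vertical strands $d_ju_j$, $j=1,2,3$, numbered from left to right, with $u_j$ at the top. A bypass in front of the page replaces them by $u_1u_2,\ d_1u_3,\ d_2d_3$. A bypass behind the page replaces them by $d_1d_2,\ u_1d_3,\ u_2u_3$.

Rules (D) and (E) do not depend on the direction of travel. Looking from the other side of the surface exchanges left and right.

**Lemma 2.1.** *Let $A=S^1\times[0,1]$ be an annulus on a tube, whose dividing set consists of two helical arcs with $t$ full twists. Attach a bypass from outside the tube, along a vertical arc in $A$.*

1. *If $t<0$, the new dividing set consists of two arcs with $t+1$ full twists.*
2. *If $t>0$, the new dividing set contains a closed curve parallel to the core of $A$.*

*Proof.* Look from outside and use the notation of (F). If $t<0$, then $u_1$ is joined to $d_3$ around the annulus, by (D). After the move, the arc through $d_1$ and $u_3$ omits this turn, and the arc through $d_2$ and $u_2$ traverses it backwards. Each arc therefore loses one turn. If $t>0$, then $u_3$ is joined to $d_1$ around the annulus, and the new strand $d_1u_3$ closes up. ∎

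The next lemma says that the absence of bypasses forces the dividing curve of a ball to spiral.

**Lemma 2.2.** *Let $B$ be a tight ball with convex boundary, viewed from outside. Let $\alpha\subset\partial B$ be an arc transverse to $\Gamma_{\partial B}$, no subarc of which is the attaching arc of a bypass in $B$. Suppose that we cross $\alpha$ along $\Gamma_{\partial B}$, with at least two points of $\alpha\cap\Gamma_{\partial B}$ on our right. Then we next meet $\alpha$ at the second of these points, crossing in the same direction.*

*Proof.* Draw $\alpha$ horizontally, with intersection points $x_1,\dots,x_m$ from left to right. Take a small disk about the subarc through $x_k,x_{k+1},x_{k+2}$, labeled as in (F). Outside this disk, $\Gamma_{\partial B}$ consists of three disjoint arcs. Of the five possible matchings of their endpoints, only the two listed in (F) make $\Gamma_{\partial B}$ connected.

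Suppose the outside matching were $u_1u_2,\ d_1u_3,\ d_2d_3$. Then a bypass move from behind the page would leave the dividing set connected, and the bypass would exist by (C). So the outside matching is $d_1d_2,\ u_1d_3,\ u_2u_3$.

Orient $\Gamma_{\partial B}$ upward at $x_1$. It is then directed upward at the odd points and downward at the even points. Let $I_k$ be the oriented arc of $\Gamma_{\partial B}$ from the odd to the even member of $\{x_k,x_{k+1}\}$. The matching just found says that $x_{k+2}\in I_k$. Hence $I_1\supset I_2\supset\cdots$, and the points occur along $\Gamma_{\partial B}$ in the cyclic order
$$x_1,\ x_3,\ x_5,\ \dots,\ x_6,\ x_4,\ x_2 .$$
Thus the arc leaving $x_k$ upward next meets $\alpha$ at $x_{k+2}$, from below. Traversing this arc in its two directions gives the lemma. ∎

## 3. From thickness to bounded twisting

In this section we assume Theorem 1.2.

*Proof of Theorem 1.1.* Let $C$ be the constant that Theorem 1.2 provides for the exterior of $K$. Suppose that $\xi$ is tight and that some solid torus representing $K$ has slope at least $C$. By (A), it contains a solid torus $N$ with two dividing curves of slope $C$. The exterior of $N$ is tight, so Theorem 1.2 thickens $N$ to a solid torus of slope $\infty$. This contradicts (A). ∎

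*Proof of Theorem 1.3.* Write $w(K)=p/q$ in lowest terms, with $q>0$, and choose $p',q'$ with $pq'-qp'=1$. Put $\mu'=p\mu+q\lambda$ and $\lambda'=p'\mu+q'\lambda$. The basis $(\mu',\lambda')$ has the same orientation as $(\mu,\lambda)$, so it consists of the meridian and a longitude of the dual knot in $p/q$-surgery on $K$. Since $K$ is nontrivial, $\mu'$ bounds no disk in the exterior, and Theorem 1.2 applies in this basis.

In the original coordinates, the curve $\lambda'+n\mu'$ has slope
$$s_n=\frac pq-\frac1{q(q'+nq)},$$
which is less than $w(K)$ for large $n$. By the definition of width and (A), some solid torus representing $K$ has two dividing curves of slope $s_n$. For large $n$, Theorem 1.2 thickens it to slope $p/q$.

If $w(K)$ were $\overline{tb}(K)+1$, this solid torus would contain a Legendrian representative with $tb=\overline{tb}(K)+1$, again by (A). That is impossible. ∎

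## 4. Verification of one-sided thickness

**Theorem 1.2.** *If $\mu$ bounds no disk in $Z$, then for all large $n$, every tight contact structure on $Z$ with two dividing curves of slope $n$ on the boundary contains a boundary-parallel convex torus of slope $\infty$.*

We assume that $n$ is large and that no such torus exists, and we construct a disk bounded by $\mu$. First we remove all available bypasses from a system of tunnels (Lemma 4.1). The dividing curves then fall into boundedly many spirals (Lemmas 4.2 and 4.3), each of which satisfies a holonomy equation (Lemma 4.4). Finally we assemble the spirals into a surface (Lemma 4.5) and compute its Euler characteristic.

*Proof.* We begin with choices that do not depend on the contact structure. Take disjoint properly embedded arcs $\tau_1,\dots,\tau_g\subset Z$ such that removing their tubular neighborhoods leaves a handlebody $W$. Put $H=\partial W$. Let $A_0\subset H\cap\partial Z$ be an annulus with core $\mu$. For $i\ge1$, let $A_i\subset H$ be a meridional annulus on the tube about $\tau_i$.

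Draw two parallel curves of slope $0$ on $\partial Z$, each crossing $A_0$ once. We may assume that the endpoints of the $\tau_i$ lie on these curves. Join their loose ends by two arcs along each tube, so that the division of $\partial Z$ into two regions extends over $H$. Call the resulting multicurve $\Gamma(0)$.

Choose coordinates $(\theta,z)\in\mathbb R/2\pi\mathbb Z\times[0,1]$ on each $A_i$ in which $\Gamma(0)$ is $\{\theta\in\pi\mathbb Z\}$. For $t=(t_0,\dots,t_g)\in\mathbb Z^{g+1}$, let $\Gamma(t)$ agree with $\Gamma(0)$ outside the annuli, and set
$$\Gamma(t)\cap A_i=\{\theta-2\pi t_iz\in\pi\mathbb Z\}.$$
We direct $\theta$ so that $t_i>0$ corresponds to positive twisting of the tube. An arc in $A_i$ is *vertical* if $\theta$ is constant on it.

Let $D$ be a union of disjoint disks that cuts $W$ into a ball $B$. After an isotopy, we may assume the following:

- $\partial D$ is transverse to $\Gamma(0)$.
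- $\partial D$ meets the annuli in vertical segments disjoint from $\Gamma(0)$. We call these segments *sides*.
- Every annulus and every component of $\partial D$ contains a side.

The last condition can be arranged by finger moves, since we never need intersections to be minimal. The sides cut the annuli into rectangles, which we call *strips*. Write $2\pi\omega_\sigma$ for the angular width of a strip $\sigma$. The widths $\omega_\sigma$ in each annulus sum to $1$.

From now on, *bounded* means bounded by a constant depending only on these choices.

**Lemma 4.1.** *Suppose that $\xi$ is tight on $Z$, has two dividing curves of slope $n>0$ on $\partial Z$, and contains no boundary-parallel convex torus of slope $\infty$. Then $W$ carries a tight contact structure with convex boundary such that:*

1. *$\Gamma_H=\Gamma(t)$, where $t_0=n$ and $t_i<0$ for $i\ge1$;*
2. *no vertical arc in any $A_i$ is the attaching arc of a bypass in $W$.*

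*Proof.* Isotop $\xi$ so that $\Gamma_{\partial Z}$ is obtained from our two curves of slope $0$ by $n$ twists in $A_0$. Make the arcs $\tau_i$ Legendrian, keeping their endpoints on $\Gamma_{\partial Z}$, and stabilize them until their twisting numbers relative to $\Gamma(0)$ are negative. Removing their standard neighborhoods gives a copy of $W$ with convex boundary, as in the construction of partial open books [HKM]. This copy satisfies (1).

If some $A_i$ with $i\ge1$ has a bypass in $W$ along a vertical arc, attach it. By Lemma 2.1(1), we obtain a smaller copy of $W$ in which $t_i$ has increased by one. It still shares $A_0$ with $\partial Z$. A vertical segment in $A_i$ meets $\Gamma(t)$ in $2|t_i|$ points and an attaching arc needs three, so the move requires $t_i\le-2$. The process therefore stops, with (1) still true.

A bypass along a vertical arc in $A_0$ would be a bypass for $\partial Z$. By Lemma 2.1(2), it would produce a boundary-parallel torus of slope $\infty$. Hence (2) holds. ∎

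Fix a contact structure as in Lemma 4.1. Make $\partial D$ Legendrian and $D$ convex, cut along $D$, and round the edges. The sphere $\partial B$ contains two copies $D^+$ and $D^-$ of $D$. Its dividing set $\Gamma_{\partial B}$ is a single curve, which we orient and view from outside $B$. This curve is a cyclic sequence of *pieces*, alternately arcs of $\Gamma_H\setminus\partial D$ and arcs of $\Gamma_{D^\pm}$, joined by half steps along the edges.

Two kinds of pieces will matter:

- A *passage* is a piece that crosses a strip from one side to the other.
- A *chord* is an arc of $\Gamma_D$ each of whose endpoints lies on a side, between two points of $\Gamma_H$ on that side. Each chord gives one piece in $D^+$ and one in $D^-$.

The multicurve $\Gamma(t)$ is independent of $t$ outside the annuli, and it meets each annulus in two arcs. So the number of pieces of any other kind is bounded.

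**Lemma 4.2.** *No chord joins a side to itself. The chords joining two given sides are parallel, and their endpoints are consecutive on both sides.*

*Proof.* A chord joining a side to itself cuts off a half-disk along that side. An innermost dividing arc in this half-disk has adjacent endpoints. By (B), it gives a bypass along a subarc of the side, contrary to Lemma 4.1(2).

Two chords joining the same two sides cobound a rectangle. Every dividing arc in the rectangle is a chord, and by the first statement it joins those two sides. ∎

We group the passages and chords into *bands*. The passages in a strip $\sigma$ form one band, also denoted $\sigma$. A family $f$ of chords joining two given sides gives two bands, $f^+\subset D^+$ and $f^-\subset D^-$. There are boundedly many possible bands.

Call a piece *inner* if it belongs to a band and has at least two further members of that band on each side. A *run* is a maximal sequence of consecutive inner pieces of $\Gamma_{\partial B}$. All but boundedly many pieces are inner, so the number of runs is at most some constant $C_1$.

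**Lemma 4.3.** *If a run visits some strip twice, then the sequence of bands that it visits is periodic. A period visits each strip at most once, and after one period the run has moved two steps to the right.*

*Proof.* For an inner piece $P$, let $P^{+2}$ and $P^{-2}$ be the members of its band two steps to the right and to the left. Edge-rounding shifts all endpoints along an edge by the same amount. So if an inner piece $P$ is followed by an inner piece $Q$, then $P^{\pm2}$ is followed by $Q^{\pm2}$.

Let the run be $P_1,\dots,P_\ell$. Choose $a<b$, with $b-a$ minimal, such that $P_a$ and $P_b$ are passages in the same strip. Let $\alpha$ be a vertical arc crossing all the passages of that strip. A bypass in $B$ along a subarc of $\alpha$ would also be a bypass in $W$, so Lemma 2.2 applies to $\alpha$. It shows that $P_b=P_a^{+2}$, traversed in the same direction.

Induction forwards and backwards, using the first paragraph, gives $P_{j+b-a}=P_j^{+2}$ whenever both indices lie between $1$ and $\ell$. The minimality of $b-a$ shows that no strip repeats within a period. ∎

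We call such a run *periodic*. The cyclic sequence of bands in one period is its *cycle*. There are only finitely many possible cycles, and runs that are not periodic have bounded length.

Put $\epsilon_\sigma=+1$ for strips in $A_0$ and $\epsilon_\sigma=-1$ for all other strips.

**Lemma 4.4.** *There are real numbers $c(f^\pm)$, with $c(f^-)=-c(f^+)$, such that the cycle $\kappa$ of every periodic run satisfies*
$$2=\sum_{f^\pm\in\kappa}\bigl(1+c(f^\pm)\bigr)+\sum_{\sigma\in\kappa}2\epsilon_\sigma\omega_\sigma. \tag{4.1}$$

*Proof.* On $A_i$, the function $2|t_i|z$ measures height in steps. We may assume that on each side the endpoints of chords lie midway between the points of $\Gamma_H$. When crossing a strip or a side, let $\rho=\pm2|t_i|z$, with the sign chosen so that $\rho$ increases to our right. By Lemma 4.3, $\rho$ increases by $2$ over one period. This increase has three kinds of contribution.

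*Strips.* Looking from outside $B$ means looking from inside the tubes. By (D), a passage across $\sigma$ changes $\rho$ by $2\epsilon_\sigma\omega_\sigma$.

*Edges.* By (E), each edge adds $\frac12$. There are two edges for each chord.

*Chords.* By Lemma 4.2, all members of a band $f^\pm$ change $\rho$ by the same amount, which we call $c(f^\pm)$. Reversing the direction of travel exchanges the two endpoints and negates $\rho$ at both, so $c(f^\pm)$ does not depend on that direction. The copies $D^+$ and $D^-$ show $D$ from opposite sides. Passing from one to the other negates $\rho$ at both endpoints without exchanging them. Hence $c(f^-)=-c(f^+)$.

Adding these contributions gives (4.1). ∎

Next we close up the spirals. For each periodic run, choose a vertical arc crossing all the passages of one strip in its cycle, with different arcs for different runs. A *turn* of the run is the simple closed curve formed by one period, starting and ending on this arc, together with the segment of the arc joining its ends.

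The closing segment of a turn has exactly one point of $\Gamma_{\partial B}$ in its interior. A turn also crosses the vertical arc of any other run at most once. Since distinct runs are disjoint, a turn of one run meets at most two turns of another.

Call a run *long* if it has more than $2C_1$ turns. Choosing one at a time, we obtain pairwise disjoint turns $\gamma_1,\dots,\gamma_r$, one from each long run. Let $\kappa_1,\dots,\kappa_r$ be their cycles. For a band $\beta$ and $u\in\mathbb R^r$, put
$$N_\beta(u)=\sum_{a=1}^r u_a\cdot(\text{number of occurrences of }\beta\text{ in }\kappa_a).$$

**Lemma 4.5.** *There is a constant $C$ such that, if $n\ge C$, there are nonnegative integers $u_1,\dots,u_r$ and $\nu_0,\dots,\nu_g$, with $\nu_0>0$, satisfying*
$$N_\sigma(u)=\nu_i\ \text{ for every strip }\sigma\subset A_i,\qquad N_{f^+}(u)=N_{f^-}(u)\ \text{ for every }f.$$

*Proof.* Let $q_a$ be the number of turns of the $a$-th long run. All but boundedly many pieces lie in these turns. So $N_\beta(q)$ differs by a bounded amount from the number of pieces in $\beta$.

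The bands $f^+$ and $f^-$ have equally many pieces, and a strip in $A_i$ contains $2|t_i|$ passages up to a bounded error. Fix a strip $\sigma_0\subset A_0$. There is then an integer constant $C_2$ such that $N_{\sigma_0}(q)\ge2n-C_2$ and $q$ lies in the rational polyhedron
$$\mathcal P=\bigl\{u\in\mathbb R^r_{\ge0}:\ |N_\sigma(u)-N_{\sigma'}(u)|\le C_2,\ \ |N_{f^+}(u)-N_{f^-}(u)|\le C_2\bigr\}.$$
Here $\sigma,\sigma'$ range over pairs of strips in the same annulus, and $f$ ranges over the families of chords.

The polyhedron $\mathcal P$ and the function $N_{\sigma_0}$ depend only on the list $\kappa_1,\dots,\kappa_r$. There are finitely many possible lists. Choose $C$ so that $2C-C_2$ exceeds the maximum of $N_{\sigma_0}$ on $\mathcal P$ for every list for which that maximum is finite.

If $n\ge C$, then $N_{\sigma_0}$ is unbounded on the polyhedron of our list. It is therefore positive on some integral vector $u$ in the recession cone of $\mathcal P$. That cone is defined by $u\ge0$, $N_\sigma(u)=N_{\sigma'}(u)$ and $N_{f^+}(u)=N_{f^-}(u)$, so $u$ is as required. ∎

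Assume that $n\ge C$, and take $u_a$ parallel copies of each $\gamma_a$. These disjoint curves cross every strip of $A_i$ in $\nu_i$ arcs. Isotop them so that the arcs are horizontal, at the same $\nu_i$ heights throughout $A_i$.

On $D^+$ and $D^-$ we now see two systems of disjoint arcs with the same endpoints. They have the same number of arcs joining each pair of sides, and none joining a side to itself. They are therefore isotopic relative to their endpoints, and we may assume that they agree.

Span the curves by disjoint disks in $B$, and glue $D^+$ to $D^-$. The result is a properly embedded surface $F\subset W$, possibly nonorientable. Its boundary consists of $\nu_i$ core circles of $A_i$ for each $i$.

Since $\nu_0>0$, some component $F_0$ of $F$ meets $A_0$. Suppose that $F_0$ is made of $d$ disks, meets $D$ in $e$ arcs, and has $b_i$ boundary circles in $A_i$. Then $\chi(F_0)=d-e$.

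Add the equations (4.1) over the $d$ disks. Each arc of $F_0\cap D$ appears once on $D^+$ and once on $D^-$. It contributes $2$, because its two constants $c(f^\pm)$ cancel. Each boundary circle crosses every strip of its annulus once. It contributes $+2$ if it lies in $A_0$ and $-2$ otherwise. Thus
$$2d=2e+2b_0-2\sum_{i\ge1}b_i,\qquad\text{that is,}\qquad \chi(F_0)=b_0-\sum_{i\ge1}b_i .$$

Cap off the boundary circles in $A_1,\dots,A_g$ with meridian disks of the tunnels. We obtain a connected, properly embedded surface in $Z$ with $b_0\ge1$ boundary components, all parallel to $\mu$, and with Euler characteristic $b_0$. A connected surface with nonempty boundary and positive Euler characteristic is a disk. Hence $\mu$ bounds a disk in $Z$, contrary to hypothesis. This proves Theorem 1.2. ∎

## 5. Unboundedness of rotation numbers

**Theorem 1.4.** *On some Stein fillable hyperbolic 3-manifold with $b_1=1$ and trivial contact bundle, every knot type of infinite order in homology has Legendrian representatives with the same contact framing and with rotation numbers unbounded in both directions.*

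The starting point is a contactomorphism of $S^1\times S^2$ studied by Ding and Geiges [DG2]. We include its construction.

**Lemma 5.1.** *The standard contact $S^1\times S^2$ has a contactomorphism $\phi$, smoothly isotopic to the identity, such that $r(\phi(L))=r(L)+2[L]$ for every oriented Legendrian knot $L$. Here $[L]\in H_1(S^1\times S^2)\cong\mathbb Z$, for a suitable choice of generator.*

*Proof.* Let $\theta$ be the coordinate on $S^1$, and regard $S^2$ as the unit sphere in $\mathbb R^3$. Put
$$\alpha_s=\bigl(z+s(x^2+y^2)\bigr)\,d\theta+x\,dy-y\,dx.$$
The form $\alpha_0$ defines the standard contact structure. A direct computation shows that $\alpha_s\wedge d\alpha_s$ is independent of $s$, so every $\alpha_s$ is a contact form.

Let $\Phi$ rotate the sphere $\{\theta\}\times S^2$ through the angle $2\theta$ about the $z$-axis. Then $\Phi^*\alpha_0=\alpha_2$. Since $\pi_1SO(3)=\mathbb Z/2$, the map $\Phi$ is isotopic to the identity. Gray's theorem gives an isotopy $\psi_s$ carrying $\ker\alpha_0$ to $\ker\alpha_s$. Set $\phi=\Phi\circ\psi_2$.

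The derivative $\dot\alpha_s$ vanishes to second order along the circle $\ell=S^1\times\{(0,0,1)\}$. So $\psi_s$ agrees with the identity to first order along $\ell$. Hence $\phi$ fixes $\ell$ pointwise and acts on the contact planes along $\ell$ by a loop of degree $\pm2$. A trivialization of the contact structure and its pullback by $\phi$ therefore differ by twice a generator of $H^1(S^1\times S^2)$. This gives the formula. ∎

*Proof of Theorem 1.4.* By Myers [My], there is a null-homologous knot in $S^1\times S^2$ with hyperbolic complement. Let $\Lambda$ be a Legendrian representative. The knots $\Lambda$ and $\phi(\Lambda)$ are smoothly isotopic and have the same $tb$. By Lemma 5.1, they also have the same rotation number.

Smoothly isotopic Legendrian knots have a common stabilization. This is proved in [FT] for $\mathbb R^3$ and in [DG1] for all contact 3-manifolds. As the invariants of $\Lambda$ and $\phi(\Lambda)$ agree, both require the same numbers of positive and negative stabilizations. So after stabilizing $\Lambda$, we may assume that it is Legendrian isotopic to $\phi(\Lambda)$.

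Stabilize further, so that $r(\Lambda)=0$ and $tb(\Lambda)$ is very negative. Let $(Y,\xi)$ be the result of Legendrian surgery on $\Lambda$. It is Stein fillable, it has $b_1(Y)=1$, and it is hyperbolic by Thurston's Dehn surgery theorem. Since $r(\Lambda)=0$, the trivialization on the exterior of $\Lambda$ extends over the surgery torus [Go].

After a contact isotopy, $\phi$ is the identity on a standard neighborhood of $\Lambda$. It then induces a contactomorphism $h$ of $(Y,\xi)$. The mapping class group of $Y$ is finite, by Mostow rigidity and Waldhausen's theorem on Haken manifolds [Wa]. So some power $h^m$, with $m\ge1$, is smoothly isotopic to the identity.

Given a knot type of infinite order in $H_1(Y)$, choose a Legendrian representative $L$ outside the surgery torus. Its class $[L]\in H_1(S^1\times S^2)$ is nonzero. The knots $h^{mk}(L)$, for $k\in\mathbb Z$, are all isotopic to $L$ as contact-framed knots. By Lemma 5.1,
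$$r\bigl(h^{mk}(L)\bigr)=r(L)+2mk\,[L],$$
which is unbounded in both directions. ∎

## References

[BE] K. Baker and J. Etnyre, Rational linking and contact geometry, in *Perspectives in Analysis, Geometry, and Topology*, Progr. Math. **296**, Birkhäuser, 2012, 19–37.

[Be] D. Bennequin, Entrelacements et équations de Pfaff, *Astérisque* **107–108** (1983), 87–161.

[Ch] V. Chernov, Relative framing of transverse knots, *Int. Math. Res. Not.* (2004), 2773–2795.

[CGH] V. Colin, E. Giroux and K. Honda, Finitude homotopique et isotopique des structures de contact tendues, *Publ. Math. IHÉS* **109** (2009), 245–293.

[DG1] F. Ding and H. Geiges, Handle moves in contact surgery diagrams, *J. Topol.* **2** (2009), 105–122.

[DG2] F. Ding and H. Geiges, The diffeotopy group of $S^1\times S^2$ via contact topology, *Compos. Math.* **146** (2010),1096–1112.

[El] Y. Eliashberg, Contact 3-manifolds twenty years since J. Martinet's work, *Ann. Inst. Fourier* **42** (1992), 165–192.

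[EH] J. Etnyre and K. Honda, Cabling and transverse simplicity, *Ann. of Math.* **162** (2005), 1305–1333.

[ELT] J. Etnyre, D. LaFountain and B. Tosun, Legendrian and transverse cables of positive torus knots, *Geom. Topol.* **16** (2012), 1639–1689.

[FT] D. Fuchs and S. Tabachnikov, Invariants of Legendrian and transverse knots in the standard contact space, *Topology* **36** (1997), 1025–1053.

[Gi1] E. Giroux, Convexité en topologie de contact, *Comment. Math. Helv.* **66** (1991), 637–677.

[Gi2] E. Giroux, Structures de contact sur les variétés fibrées en cercles au-dessus d'une surface, *Comment. Math. Helv.* **76** (2001), 218–262.

[Go] R. Gompf, Handlebody construction of Stein surfaces, *Ann. of Math.* **148** (1998), 619–693.

[H1] K. Honda, On the classification of tight contact structures I, *Geom. Topol.* **4** (2000), 309–368.

[H2] K. Honda, Gluing tight contact structures, *Duke Math. J.* **115** (2002), 435–478.

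[HKM] K. Honda, W. Kazez and G. Matić, The contact invariant in sutured Floer homology, *Invent. Math.* **176** (2009), 637–676.

[K] Y. Kanda, The classification of tight contact structures on the 3-torus, *Comm. Anal. Geom.* **5** (1997), 413–438.

[LM] P. Lisca and G. Matić, Stein 4-manifolds with boundary and contact structures, *Topology Appl.* **88** (1998), 55–66.

[Mc] A. McCullough, Legendrian large cables and new phenomenon for nonuniformly thick knots, *Algebr. Geom. Topol.* **23** (2023), 2561–2591.

[MR] T. Mrowka and Y. Rollin, Legendrian knots and monopoles, *Algebr. Geom. Topol.* **6** (2006), 1–69.

[My] R. Myers, Excellent 1-manifolds in compact 3-manifolds, *Topology Appl.* **49** (1993), 115–127.

[Wa] F. Waldhausen, On irreducible 3-manifolds which are sufficiently large, *Ann. of Math.* **87** (1968), 56–88.
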